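# FLUID-RIGID BODY INTERACTION IN A COMPRESSIBLE CONDUCTING FLUID WITH DENSITY-DEPENDENT AND ANISOTROPIC VISCOSITY

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study rigid bodies moving in a three-dimensional compressible, electrically conducting fluid whose viscosity is a general bounded and coercive fourth order tensor. The tensor may depend on the density, the magnetic induction, time and position. Our main result is the global existence of weak solutions for all finite energy data and all adiabatic exponents $\gamma>3/2$. The anisotropy need not be small, and no algebraic relation between the viscosity coefficients is imposed. Without bodies and magnetic field, this solves the existence problem for the compressible Navier-Stokes equations with bounded, non-degenerate density-dependent viscosities, and with arbitrary anisotropic viscosities. The proof replaces the effective viscous flux identity by an energy identity for the oscillations of the velocity gradient. We obtain it by projecting this gradient onto an algebra of sequences transported by the flow.

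## 1 Introduction

In this article we construct global weak solutions for rigid bodies carried by a compressible, electrically conducting fluid with density-dependent and anisotropic viscosity. For two constant viscosity coefficients and insulating bodies, the problem was solved by Scherz [21], who built on the mechanical result of Feireisl [12] and on the incompressible result [1]. A magnetic field, however, singles out a direction, and the viscosity of a plasma is a tensor which depends on the field and on the density [2]. The restriction to constant coefficients is inherited from the existence theory for the compressible Navier-Stokes equations. To our knowledge, our result is new already for these equations, see Corollary 2.1.

We recall what is known about them. For constant coefficients $\nu,\lambda$, weak solutions were constructed by Lions [17] for $\gamma\ge 9/5$ and by Feireisl, Novotný and Petzeltová [15] for $\gamma>3/2$. The recent preprint [16] reaches $\gamma>4/3$ on the torus. Isotropic viscosities with some spatial regularity, such as functions of the temperature, are also admissible [14].

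Density-dependent viscosities have been treated for large data only under structural assumptions. Vaigant and Kazhikhov [22] consider two dimensions with constant $\nu$ and $\lambda=\rho^\beta$. The results [7, 23] rest on the entropy of Bresch and Desjardins [5], which requires $\lambda=2(\rho\nu'-\nu)$. The case of general bounded functions $\nu(\rho)\geq\underline\nu>0$ and $\lambda(\rho)$ has remained open.

For anisotropic viscosities, Bresch and Jabin [6] obtained weak solutions when the coefficients are independent of $x$ and $\rho$, the anisotropy is small and $\gamma$ is large. Bresch and Burtea treated the quasi-stationary Stokes system [3] and the stationary Navier-Stokes system [4]. These are the results closest to ours. Their argument uses a square integrable pressure, which is not available in the time-dependent problem.

The difficulty lies in the strong convergence of approximate densities $\rho_n$. In the isotropic case the oscillations of the pressure are a multiple of those of $\operatorname{div}u_n$. In general they are linked through an elliptic system with oscillating coefficients. One would like to test this system by $u_n-u$, but neither the pressure nor the time derivative allows it. We proceed in three steps.

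1. The sequences with a bounded material derivative along $u_n$ form an algebra. By Calderón's commutator estimate, this algebra is invariant under Riesz transforms. Each of its elements yields a test function for the momentum equation.
2. We project $\nabla u_n$ onto the closure of the algebra. The projection preserves gradients and commutes with the viscosity tensor. Since the *variance* of the pressure turns out to be integrable, the projected gradient is an admissible test function.
3. The resulting identity shows that the relative defect $1-\rho^\gamma/\overline{\rho^\gamma}$ grows at most linearly, at a rate controlled by $|\nabla u|^2$. It vanishes initially, and a renormalization shows that it remains zero.

The first two steps are the main novelty. The commutator approach to the effective viscous flux is due to Lions [17]. Our variance bound is modelled on Feireisl's oscillation defect measure [11]. Comparing $\overline{\rho^\gamma}$ with $\rho^\gamma$ through the dissipation is the idea of [3, 4], and the propagation of a vanishing defect at an unbounded rate appears in Masmoudi's work on polymeric flows [18].

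We describe the model below and state the main result in Section 2. Sections 3 and 4 introduce and solve an approximate system. Section 5 contains the compactness theorem for the density. We apply it in the two limit passages of Sections 6 and 7. The quoted results are collected in the appendix.

### 1.1 Model

Let $T>0$, let $\Omega\subset\mathbb R^3$ be a bounded domain and set $Q:=(0,T)\times\Omega$. The bodies occupy open sets $S^i(t)\subset\Omega$, $i=1,\dots,m$, where $m=0$ is allowed. We write
$$Q^s:=\Big\{(t,x)\in Q:\ x\in \bigcup_iS^i(t)\Big\},\qquad Q^f:=Q\setminus\overline{Q^s}.$$
The conductivity $\sigma$ equals a constant $\sigma^f>0$ in the fluid and a constant $\sigma^i\ge0$ in the $i$-th body. The part of $Q^s$ occupied by the insulating bodies, those with $\sigma^i=0$, is denoted by $Q^0$. The magnetic permeability $\mu>0$ is constant.

### 1.2 Mechanical subsystem

In $Q^f$ the density $\rho$ and the velocity $u$ satisfy
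$$\partial_t\rho+\operatorname{div}(\rho u)=0,\tag{1.1}$$
$$\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+a\nabla\rho^\gamma=\operatorname{div}\big(\mathbb A(t,x,\rho,B)\mathbb D(u)\big)+\rho g+\tfrac1\mu\operatorname{curl}B\times B,\tag{1.2}$$
where $a>0$ and $\mathbb D(u):=(\nabla u)^{\rm sym}$. The bodies obey Newton's laws under the fluid stress, the force $\rho g$ and the Lorentz force. The fluid adheres to the bodies and to $\partial\Omega$.

The viscosity tensor $\mathbb A(t,x,r,B)$ is a linear map on symmetric matrices, not necessarily self-adjoint. It is measurable in $(t,x)$ and continuous in $(r,B)\in[0,\infty)\times\mathbb R^3$. We assume that there are constants $L,\underline\nu>0$ and $\kappa\in\mathbb R$ with
$$|\mathbb A|\le L,\qquad |\mathbb A(t,x,r,B)-\mathbb A(t,x,r',B)|\le L|\ln r-\ln r'|\quad\text{for } r,r'>0,\tag{1.3}$$
$$\tilde{\mathbb A}Z:Z\ge\underline\nu|Z|^2\quad\text{for } Z\in\mathbb R^{3\times3},\qquad\text{where }\ \tilde{\mathbb A}Z:=\mathbb AZ^{\rm sym}+\kappa\big((\operatorname{tr}Z)\operatorname{Id}-Z^T\big).\tag{1.4}$$
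The $\kappa$-term comes from a null Lagrangian: for $u\in H^1_0(\Omega)$,
$$\operatorname{div}(\tilde{\mathbb A}\nabla u)=\operatorname{div}(\mathbb A\mathbb D(u)),\qquad\int_\Omega\tilde{\mathbb A}\nabla u:\nabla u=\int_\Omega\mathbb A\mathbb D(u):\mathbb D(u).\tag{1.5}$$

Condition (1.4) holds with $\kappa=\underline\nu$ whenever
$$\mathbb AD:D\ge2\underline\nu\,\big|D-\tfrac13(\operatorname{tr}D)\operatorname{Id}\big|^2$$
for all symmetric $D$. Thus no bulk viscosity is needed. In particular, we cover the stress
$$2\nu(\rho)\mathbb D(u)+\lambda(\rho)\operatorname{div}u\operatorname{Id},\qquad\nu\ge\underline\nu,\quad2\nu+3\lambda\ge0,\tag{1.6}$$
for all bounded $\nu,\lambda\in C([0,\infty))\cap C^1((0,\infty))$ with $r\nu'(r)$ and $r\lambda'(r)$ bounded. The constant coefficients $\nu>0$, $\nu+\lambda\ge0$ of [21] satisfy (1.4) with $\kappa=\nu$. Viscosities which are unbounded or vanish in vacuum are not covered.

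### 1.3 Electromagnetic subsystem

We use the Maxwell system in the magnetohydrodynamic approximation, with a given current $J$:
$$\begin{gathered}\tfrac1\mu\operatorname{curl}B=\sigma(E+u\times B)+J\ \text{ in }Q\setminus Q^0,\qquad\operatorname{curl}B=0\ \text{ in }Q^0,\\ \partial_tB+\operatorname{curl}E=0,\qquad\operatorname{div}B=0\ \text{ in }Q.\end{gathered}\tag{1.7}$$
On $\partial\Omega$ we require $B\cdot\mathrm n=0$ and $E\times\mathrm n=0$. Both $B$ and the tangential part of $E$ are continuous across the surfaces of the bodies. We denote the resistivity by $\alpha:=1/\sigma$ in $Q\setminus Q^0$. In $Q^0$, where its value plays no role, we set $\alpha:=1$.

## 2 Variational formulation and main result

### 2.1 Notation

Densities and velocities are extended by zero outside of $\Omega$. We set
$$V:=\{b\in H^1(\Omega):\ \operatorname{div}b=0,\ b\cdot\mathrm n|_{\partial\Omega}=0\}.$$
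The data satisfy $g,J\in L^\infty(Q)$ and
$$\begin{gathered}0\le\rho_0\in L^\gamma(\Omega),\qquad(\rho u)_0=0\ \text{ on }\{\rho_0=0\},\qquad|(\rho u)_0|^2/\rho_0\in L^1(\Omega),\\ B_0\in L^2(\Omega),\qquad\operatorname{div}B_0=0,\qquad B_0\cdot\mathrm n|_{\partial\Omega}=0.\end{gathered}\tag{2.1}$$

Let $\mathcal Z$ be the set of all $\zeta\in C^1([0,\infty))$ which are constant for large arguments. We call $(\rho,u)$ a *renormalized solution with initial value* $\rho_0$ if, after setting $\rho=\rho_0$ and $u=0$ for $t<0$,
$$\partial_t\zeta(\rho)+\operatorname{div}(\zeta(\rho)u)+\big(\rho\zeta'(\rho)-\zeta(\rho)\big)\operatorname{div}u=0\quad\text{in }\mathcal D'((-\infty,T)\times\mathbb R^3)\tag{2.2}$$
for $\zeta(r)=r$ and for all $\zeta\in\mathcal Z$.

Following [12], we call $u$ *compatible* with isometries $X^i(t;\cdot)$ if each $X^i$ is the flow of a rigid velocity field which coincides with $u$ almost everywhere in $S^i(t):=X^i(t;S^i_0)$. The spaces of test functions are
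$$\begin{aligned}\mathcal T(S)&:=\{\phi\in\mathcal D([0,T)\times\Omega):\ \mathbb D(\phi)=0\text{ near }\overline{Q^s}\},\\ \mathcal Y(S)&:=\{b\in\mathcal D([0,T)\times\Omega):\ \operatorname{curl}b=0\text{ near }\overline{Q^0}\}.\end{aligned}$$

### 2.2 Weak solutions

We adopt the concept of solution of [21], with the initial conditions built into the integral identities.

**Definition 2.1.** *A weak solution consists of isometries $X^i$ and functions*
$$0\le\rho\in L^\infty(0,T;L^\gamma)\cap C([0,T];L^1),\qquad u\in L^2(0,T;H^1_0),\qquad B\in L^\infty(0,T;L^2)\cap L^2(0,T;V)$$
*with the following properties. The velocity is compatible with the $X^i$, the pair $(\rho,u)$ satisfies (2.2), and $\operatorname{curl}B=0$ in $Q^0$. For all $\phi\in\mathcal T(S)$ and $b\in\mathcal Y(S)$,*
$$\int_Q\rho u\cdot\partial_t\phi+\big(\rho u\otimes u+a\rho^\gamma\operatorname{Id}-\mathbb A\mathbb D(u)\big):\mathbb D(\phi)+\big(\rho g+\tfrac1\mu\operatorname{curl}B\times B\big)\cdot\phi=-\int_\Omega(\rho u)_0\cdot\phi(0),\tag{2.3}$$
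$$\int_QB\cdot\partial_tb+\Big(u\times B-\alpha\big(\tfrac1\mu\operatorname{curl}B-J\big)\Big)\cdot\operatorname{curl}b=-\int_\Omega B_0\cdot b(0),\tag{2.4}$$
*where $\mathbb A=\mathbb A(t,x,\rho,B)$.*

### 2.3 Main result

We denote the energy by
$$\mathcal E(t):=\int_\Omega\frac12\rho|u|^2+\frac{a}{\gamma-1}\rho^\gamma+\frac1{2\mu}|B|^2\,dx$$
and the energy of the initial data by $\mathcal E_0$.

**Theorem 2.1.** *Let $T>0$ and $\gamma>3/2$. Let $\Omega\subset\mathbb R^3$ be a bounded domain of class $C^{2,\epsilon}$ for some $\epsilon>0$. Let $S^1_0,\dots,S^m_0$ be $C^2$-domains whose closures are disjoint subsets of $\Omega$. Assume (1.3), (1.4), (2.1) and $g,J\in L^\infty(Q)$. Then there exists a weak solution in the sense of Definition 2.1. For almost all $t\in(0,T)$ it satisfies*
$$\mathcal E(t)+\int_0^t\!\!\int_\Omega\mathbb A\mathbb D(u):\mathbb D(u)+\frac\alpha{\mu^2}|\operatorname{curl}B|^2\le\mathcal E_0+\int_0^t\!\!\int_\Omega\rho g\cdot u+\frac\alpha\mu J\cdot\operatorname{curl}B.\tag{2.5}$$

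For $m=0$, $B_0=0$ and $J=0$ our construction gives $B=0$, so we obtain the following.

**Corollary 2.1.** *Let $\gamma>3/2$ and let $\mathbb A(t,x,\rho)$ satisfy (1.3) and (1.4). The compressible Navier-Stokes equations in $\Omega$ with pressure $a\rho^\gamma$, viscous stress $\mathbb A(t,x,\rho)\mathbb D(u)$ and the no-slip condition have a renormalized finite energy weak solution on $(0,T)$ for all finite energy data. This applies to (1.6) and to every constant coercive anisotropic tensor.*

The values of $a$ and $\mu$ play no role, and from now on $a=\mu=1$.

## 3 Approximate system

Let $U$ be a cube containing the $1$-neighbourhood of $\Omega$. We regard it as a torus and set $U_T:=(0,T)\times U$. By $R_\varepsilon$ we denote the spatial convolution with a non-negative radial mollifier supported in the ball of radius $\varepsilon$. The approximation has two levels, indexed by $\eta>0$ and $n\in\mathbb N$.

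**The $\eta$-level** is the penalization of [12, 20], which we apply to the resistivity as well. Fix $\delta\in(0,1)$ so small that each set
$$N^i:=\{x\in S^i_0:\operatorname{dist}(x,\partial S^i_0)>\delta\}$$
is connected and has $S^i_0$ as its $\delta$-neighbourhood. For $u\in L^2(0,T;H^1_0)$ let $X[u]$ be the flow of $R_\delta u$, and define
$$d^i:=\operatorname{dist}\big(x,X[u](t;N^i)\big),\qquad\chi:=\sum_i(\delta-d^i)_+,\qquad\chi^0:=\sum_{\sigma^i=0}(\delta-d^i)_+,$$
$$\alpha:=\frac1{\sigma^f}\mathbf 1_{\{\chi=0\}}+\sum_i\alpha^i\,\mathbf 1_{\{d^i<\delta\}}.$$
Here $\alpha^i:=1/\sigma^i$ if $\sigma^i>0$, and $\alpha^i:=1$ otherwise. At time $t$ these functions depend only on $u|_{(0,t)}$. The sets $\{d^i=\delta\}$ have measure zero, because $|\nabla d^i|=1$ almost everywhere in $\{d^i>0\}$. By Lemma 8.3, the convergence $u_n\rightharpoonup u$ in $L^2(0,T;H^1_0)$ therefore implies
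$$d^i[u_n]\to d^i[u]\ \text{ uniformly},\qquad\alpha[u_n]\to\alpha[u]\ \text{ almost everywhere.}\tag{3.1}$$
On this level all of $\Omega$ is filled with a fluid with viscosity tensor
$$\mathbb A_\eta Z:=\tilde{\mathbb A}Z+\eta^{-1}\chi Z^{\rm sym}.$$

**The $n$-level** reduces the problem to constant isotropic viscosity. Set
$$\mathbb LZ:=\nu_1\big(Z+(\operatorname{tr}Z)\operatorname{Id}\big),\qquad|Z|_{\mathbb L}^2:=\mathbb LZ:Z,\qquad\mathbb C:=\mathbf 1_\Omega(\mathbb L-\mathbb A_\eta).$$
Since $\mathbb A_\eta$ is bounded and coercive,
$$\|\operatorname{Id}-\mathbb L^{-1/2}\mathbb A_\eta\mathbb L^{-1/2}\|^2\le1-c_1\nu_1^{-1}+c_2\nu_1^{-2}$$
with constants $c_1,c_2>0$ independent of $\nu_1$ and of the unknowns. This is Zarantonello's contraction argument [24]. We fix $\nu_1=\nu_1(\eta)$ so large that, for some $c_0<1$,
$$|\mathbb CZ:Z'|\le c_0|Z|_{\mathbb L}|Z'|_{\mathbb L}\qquad\text{for all }Z,Z'\in\mathbb R^{3\times 3}.\tag{3.2}$$

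We treat $\mathbb L$ implicitly and $\mathbb C$ explicitly, using lagged time averages as in [21]. Divide $(0,T)$ into intervals of length $\Delta t$. On each interval let $Mv$ be the time average of $v$ over the preceding interval, with $Mv:=0$ on the first one. The operator
$$K_n:=R_{1/n}M\tag{3.3}$$
has norm at most one on $L^q((0,t)\times U)$ for all $t$ and $q$.

Let $V_n\subset V$ be increasing finite dimensional spaces with dense union. Write
$$[B]_n:=\frac{B}{\max(1,|B|/n)},\qquad f_B:=\mathbf 1_\Omega\operatorname{curl}B\times[B]_n.$$
The approximate system consists of (2.2) and
$$\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\rho^\gamma=\operatorname{div}\mathbb S+\rho g+K_nf_B,\qquad\mathbb S:=\mathbb L\nabla u-K_n(\mathbb C\nabla u),\tag{3.4}$$
$$\frac d{dt}\int_\Omega B\cdot b=\int_\Omega\Big(R_{1/n}u\times[B]_n-(\alpha+\eta^{-1}\chi^0)\operatorname{curl}B+\alpha J\Big)\cdot\operatorname{curl}b\qquad\forall b\in V_n.\tag{3.5}$$
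Here $B(t)\in V_n$, the initial momentum is $(\rho u)_0$, and $B(0)$ is the $L^2$-projection of $B_0$ onto $V_n$.

## 4 Existence of the approximate solution

Suppose the system has been solved up to the time $k\Delta t$. On the next interval, the force $K_nf_B-\operatorname{div}K_n(\mathbb C\nabla u)$ is known and bounded. Lemma 8.1 thus provides $\rho$ and $u$ on this interval, with final values that can serve as the next initial data. The velocity determines $\chi$, $\chi^0$ and $\alpha$. Then (3.5) is an ordinary differential equation whose right-hand side is globally Lipschitz in $B$, with a constant integrable in time. This gives $B$. By induction we obtain a solution on $(0,T)$.

We sum the energy inequalities of Lemma 8.1 and add (3.5) with $b=B$. This yields
$$\mathcal E(t)+\int_0^t\!\!\int_\Omega\mathbb S:\nabla u+(\alpha+\eta^{-1}\chi^0)|\operatorname{curl}B|^2\le\mathcal E_0+\int_0^t\!\!\int_\Omega\big(\rho g\cdot u+\alpha J\cdot\operatorname{curl}B\big)+e(t),\tag{4.1}$$
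where
$$e(t):=\int_0^t\!\!\int_\Omega(Mf_B-f_B)\cdot R_{1/n}u.$$
By (3.2),
$$\int_0^t\!\!\int_\Omega\mathbb S:\nabla u\ge(1-c_0)\int_0^t\!\!\int_\Omega|\nabla u|^2_{\mathbb L}.\tag{4.2}$$

Let $c_n$ denote constants which may depend on $n$ but not on $\Delta t$. As $\|f_B\|_{L^2}\le c_n\|B\|_{L^2}$, the inequalities of Young and Gronwall bound $\mathcal E$ and $\|u\|_{L^2(0,T;H^1)}$ by $c_n$. Then (3.5) gives $\|\partial_tB\|_{L^2(0,T;V)}\le c_n$. Consequently $f_B$ is bounded by $c_n$ in $C^{0,1/2}([0,T];L^{3/2})$, and $|e(t)|\le c_n\sqrt{\Delta t}$.

We choose $\Delta t=\Delta t_n\le n^{-2}$ so small that $|e|\le1/n$. A second application of Gronwall's lemma proves the following statement.

**Proposition 4.1.** *For all $\eta$ and $n$, the system (2.2), (3.4), (3.5) has a solution $(\rho_n,u_n,B_n)$ which satisfies (4.1) with $|e|\le1/n$. For fixed $\eta$, the energies are bounded in $L^\infty(0,T)$, and $u_n$ and $B_n$ are bounded in $L^2(0,T;H^1(\Omega))$, uniformly in $n$.*

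## 5 Compactness of the density

In this section all functions are defined on the torus $U$, and $\mathcal O\subset U_T$ is an open set. We consider arbitrary sequences with the following properties.

**(H1)** We have $\rho_n\ge0$, and $\rho_n^\gamma+\rho_n|u_n|^2$ is bounded in $L^\infty(0,T;L^1)$. Moreover, $\rho_n\rightharpoonup\rho$ in $L^\gamma(U_T)$ and $u_n\rightharpoonup u$ in $L^2(0,T;H^1)$.

**(H2)** The pairs $(\rho_n,u_n)$ are renormalized solutions whose initial values converge in $L^1(U)$ to some $\rho_0$.

**(H3)** In every open set compactly contained in $\mathcal O$, for all sufficiently large $n$,
$$\partial_t(\rho_nu_n)+\operatorname{div}(\rho_nu_n\otimes u_n)+\nabla\rho_n^\gamma=\operatorname{div}\mathbb S_n+f_n,\tag{5.1}$$
with $f_n$ bounded in $L^{s_0}(U_T)$ for some $s_0>1$. On $U_T\setminus\mathcal O$ we have $\operatorname{div}u_n\to0$ in measure.

**(H4)** The stress has the form
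$$\mathbb S_n=\mathbb L\nabla u_n-K_n\big(\mathbb C_n(t,x,\rho_n)\nabla u_n\big),$$
where:

- $\mathbb L$ is constant, self-adjoint and positive definite.
- Either all $K_n$ are the identity, or they are given by (3.3) with $\Delta t_n\le n^{-2}$.
- The $\mathbb C_n$ are Carathéodory functions satisfying (3.2) with a common $c_0<1$.
- For almost all $(t,x)$, $\mathbb C_n(t,x,\cdot)\to\mathbb C(t,x,\cdot)$ locally uniformly on $[0,\infty)$, and $|\mathbb C(t,x,r)-\mathbb C(t,x,r')|\le L|\ln r-\ln r'|$.

**Theorem 5.1.** *Let $\gamma>3/2$ and assume (H1)–(H4). Then*
$$\rho_n\to\rho\ \text{ in }L^1(U_T),\qquad\rho_n^\gamma\to\rho^\gamma\ \text{ in }L^1_{\rm loc}(\mathcal O),\qquad\rho_nu_n\otimes u_n\rightharpoonup\rho u\otimes u\ \text{ in }L^1(\mathcal O).$$

It suffices to prove this for a subsequence, so we assume that $\rho_n$ generates a Young measure $\omega_{t,x}$. We write
$$\langle h\rangle:=\int h(r)\,d\omega_{t,x}(r),\qquad\operatorname{Var}h:=\frac12\iint|h(r)-h(r')|^2\,d\omega_{t,x}(r)\,d\omega_{t,x}(r').$$
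Then $\langle r\rangle=\rho$ and $\langle r^\gamma\rangle\in L^1(U_T)$. Our task is to show that $\omega_{t,x}$ is a Dirac mass.

We will need the limits of uncountably many sequences at once. We therefore fix a free ultrafilter on $\mathbb N$ and take all limits in $n$ along it. A bar denotes a weak limit. It exists for every sequence bounded in some $L^q$ with $1<q<\infty$.

Finally, let $T_1$ be smooth and concave, with $T_1(r)=r$ on $[0,1]$ and $T_1=2$ on $[3,\infty)$. For $k>0$ we set $T_k(r):=kT_1(r/k)$.

### 5.1 Transported sequences

Set $\mathcal L_nv:=\partial_tv+\operatorname{div}(vu_n)$, and let $\mathcal L$ be the same operator with the velocity $u$.

**Definition 5.1.** *A sequence $v=(v_n)$ belongs to $\mathcal X$ if $v_n$ is bounded in $L^q(U_T)$ for every $q<\infty$ and $\mathcal L_nv_n$ is bounded in $L^s(U_T)$ for every $s<2$.*

We use the following operators, which act on sequences term by term. Let $\Delta^{-1}$ be the inverse Laplacian on $U$, extended by zero to the constants, and set $\mathcal Q_{ij}:=\partial_i\partial_j\Delta^{-1}$. For matrix fields, $\mathcal QG:=\nabla\Delta^{-1}\operatorname{div}G$ is the orthogonal projection onto gradients. Let $\mathsf R_n$ be the identity if $K_n$ is the identity, and $\mathsf R_n:=R_{1/n}$ otherwise.

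**Lemma 5.1.** *The vector space $\mathcal X$ contains the smooth functions, as constant sequences, and the sequences $(\zeta(\rho_n))$ with $\zeta\in\mathcal Z$. It is closed under products and invariant under $\mathcal Q_{ij}$ and $\mathsf R$. Every $v\in\mathcal X$ is relatively compact in $L^2(0,T;H^{-1})$ and satisfies $K_n^*v_n-\mathsf R_nv_n\to0$ in $L^2(U_T)$.*

**Proof.** The first assertion follows from (H1) and (2.2). By Lemma 8.2 (ii),
$$\mathcal L_n(v_nw_n)=v_n\mathcal L_nw_n+w_n\mathcal L_nv_n-v_nw_n\operatorname{div}u_n,$$
so Hölder's inequality shows that $\mathcal X$ is closed under products. If $\mathcal K$ is $\mathcal Q_{ij}$ or $\mathsf R_n$, then
$$\mathcal L_n\mathcal Kv_n=\mathcal K\mathcal L_nv_n+\big[\operatorname{div}(u_n\mathcal Kv_n)-\mathcal K\operatorname{div}(u_nv_n)\big].$$
This is bounded in $L^s(U_T)$ for $1<s<2$ by Lemma 8.2 (i).

Since $\partial_tv_n$ is bounded in $L^s(0,T;W^{-1,s})$, the compactness follows from the Aubin-Lions lemma. Finally, in the case (3.3) we have $\|\partial_t\mathsf R_nv_n\|_{L^1(U_T)}\le cn$. Hence
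$$\|M^*\mathsf R_nv_n-\mathsf R_nv_n\|_{L^1(U_T)}\le cn\Delta t_n+c\sqrt{\Delta t_n}\to0,$$
where the second term accounts for the last time interval. Interpolation with the $L^4$-bound concludes the proof. $\square$

Let $\mathcal S$ be the space of bounded sequences in $L^2(U_T)$, with the scalar product
$$(v,w):=\lim_n\int_{U_T}v_nw_n,$$
modulo sequences of norm zero. This is a Hilbert space, the ultrapower of $L^2(U_T)$. We denote by $\mathcal H$ the closure of $\mathcal X$ in $\mathcal S$, and by $\mathsf P$ the orthogonal projection onto $\mathcal H$. The space $\mathcal H$ contains $L^2(U_T)$ as constant sequences.

For $v\in\mathcal S$ and $w\in\mathcal X$ the weak limit $\overline{vw}$ exists, and $\|\overline{vw}\|_{L^1}\le\|v\|\,\|w\|$. It therefore extends to a continuous bilinear map $\mathcal S\times\mathcal H\to L^1(U_T)$ with
$$\int_{U_T}\psi\,\overline{vw}=(v,\psi w)\qquad\forall\psi\in L^\infty(U_T).\tag{5.2}$$
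On $\mathcal H\times\mathcal H$ this map is symmetric and positive semidefinite. It thus satisfies the Cauchy-Schwarz inequality almost everywhere.

**Lemma 5.2.**

*(i) The projection $\mathsf P$ commutes with $\mathcal Q_{ij}$, with $\mathsf R$, with the multiplication by functions in $L^\infty(U_T)$, and with the multiplication by the entries of $\mathbb C_n(t,x,\rho_n)$. Moreover, $\mathsf PK=\mathsf R\mathsf P$.*

*(ii) For $v\in\mathcal S$, $w\in\mathcal H$ and $G\in\mathcal H^{3\times3}$ with $\overline G=0$, almost everywhere,*
$$\overline{vw}=\overline{(\mathsf Pv)w},\qquad\overline{(\mathsf Rv)w}=\overline{v\,\mathsf Rw},\qquad\overline{|\mathsf Rw|^2}\le\overline{|w|^2},\qquad\overline{|\mathcal QG|^2}\le\overline{|G|^2}.$$

**Proof.** (i) The listed operators are bounded and self-adjoint on $\mathcal S$, so it suffices to show that they map $\mathcal X$ into $\mathcal H$. For $\mathcal Q_{ij}$ and $\mathsf R$ this is Lemma 5.1. Since $\mathcal X$ is an algebra, a multiplier only has to be approximated by elements of $\mathcal X$ in the seminorm $\lim_n\|\cdot\|_{L^4}$.

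For a fixed bounded function this is clear. For $\mathbb C_n$ we use $|\{\rho_n>k\}|\le c/k$ and (H4), which give
$$\lim_{k\to\infty}\lim_n\big\|\mathbb C_n(t,x,\rho_n)-\mathbb C(t,x,T_k(\rho_n))\big\|_{L^4}=0.$$
Each entry of $\mathbb C$ belongs to $L^4(U_T;C([0,2k]))$. In this space the finite sums $\sum_j\psi_j(t,x)r^j$ with smooth $\psi_j$ are dense, and $\sum_j\psi_jT_k(\rho_n)^j\in\mathcal X$.

Finally, $K^*=\mathsf R$ on $\mathcal H$ by Lemma 5.1. Thus $(Kv,w)=(v,\mathsf Rw)=(\mathsf R\mathsf Pv,w)$ for all $w\in\mathcal H$.

(ii) The first identity follows from (5.2), as $\psi w\in\mathcal H$. Now let $\psi$ be smooth. The commutator $[\mathsf R_n,\psi]$ has norm $O(1/n)$ on $L^2$, so $\mathsf R$ and $\psi$ commute on $\mathcal S$. This gives the second identity, and also $\|\psi\mathsf Rw\|\le\|\psi w\|$, which is the third assertion.

The commutator $[\mathcal Q_{ij},\psi]$ is bounded from $L^2(0,T;H^{-1})$ to $L^2(U_T)$. By Lemma 5.1 it annihilates $v-\overline v$ for every $v\in\mathcal X$. By density it annihilates all elements of $\mathcal H$ with weak limit zero. Hence $\|\psi\mathcal QG\|=\|\mathcal Q(\psi G)\|\le\|\psi G\|$, which is the last assertion. $\square$

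### 5.2 Momentum equation

We begin with some classical facts, cf. [15, 17], which use only the $L^2$-bound for $\mathbb S_n$. The momentum $\rho_nu_n$ is bounded in $L^\infty(0,T;L^{2\gamma/(\gamma+1)})$, where $2\gamma/(\gamma+1)>6/5$. After decreasing $s_0>1$, the tensor $\rho_nu_n\otimes u_n$ is bounded in $L^{s_0}(U_T)$.

The continuity equation gives $\rho_n\to\rho$ in $L^2(0,T;H^{-1})$, and thus $\rho_nu_n\rightharpoonup\rho u$. For $s<2$ close to $2$, the embedding $L^{2\gamma/(\gamma+1)}\subset(W^{1,s})^*$ is compact. So (5.1) and the Arzelà-Ascoli theorem imply
$$\psi\rho_nu_n\to\psi\rho u\quad\text{in }C\big([0,T];(W^{1,s})^*\big)\qquad\forall\psi\in\mathcal D(\mathcal O).\tag{5.3}$$
In particular, $\rho_nu_n\otimes u_n\rightharpoonup\rho u\otimes u$ in $L^{s_0}(\mathcal O)$. We set $p_n:=\rho_n^\gamma$.

**Lemma 5.3.** *The pressure $p_n$ is bounded in $L^{q_0}_{\rm loc}(\mathcal O)$, for large $n$ and some $q_0>1$. For every $G\in\mathcal X^{3\times3}$,*
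$$\overline{p\operatorname{tr}\mathcal QG}-\overline p\,\operatorname{tr}\mathcal Q\overline G=\overline{\mathbb S:\mathcal Q(G-\overline G)}\quad\text{a.e. in }\mathcal O.\tag{5.4}$$

**Proof.** Set $\phi_n:=\Delta^{-1}\operatorname{div}G_n$ and $\dot\phi_n:=\partial_t\phi_n+(u_n\cdot\nabla)\phi_n$. By Lemma 5.1, the entries of $\nabla\phi_n=\mathcal QG_n$ belong to $\mathcal X$. The formula
$$\nabla\dot\phi_n=\mathcal L_n\nabla\phi_n-\nabla\phi_n\operatorname{div}u_n+\nabla\phi_n\nabla u_n$$
therefore shows that $\dot\phi_n$ is bounded in $L^s(0,T;W^{1,s})$ for all $s<2$. It follows that $\partial_t\phi_n$ is bounded in $L^s(0,T;L^q)$ for all $s<2$ and $q<6$.

Write $\Pi_n:=\mathbb S_n-p_n\operatorname{Id}$. Testing (5.1) by $\psi\phi_n$ with $\psi\in\mathcal D(\mathcal O)$ gives
$$\int\psi\,\Pi_n:\nabla\phi_n=\int\psi\rho_nu_n\cdot\dot\phi_n+\int\phi_n\cdot\big(\rho_nu_n\partial_t\psi+(\rho_nu_n\otimes u_n-\Pi_n)\nabla\psi+\psi f_n\big).\tag{5.5}$$
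This is justified by mollification as soon as the pressure term can be handled.

We first take $G_n=\zeta(\rho_n)\operatorname{Id}$ with $\zeta=(1+T_k)^\beta$ and a small $\beta>0$. In this case $\operatorname{div}(\psi\phi_n)$ is bounded, so $p_n\in L^1$ suffices. Uniformly in $k$ and $n$, the function $\phi_n$ is bounded in $L^\infty(0,T;W^{1,\gamma/\beta})$. Moreover,
$$\dot\phi_n=\nabla\Delta^{-1}\big((\zeta-\rho_n\zeta')\operatorname{div}u_n-\operatorname{div}(\zeta u_n)\big)+(u_n\cdot\nabla)\phi_n$$
is bounded in $L^2(0,T;L^q)$ with $1/q=1/6+\beta/\gamma$. For sufficiently small $\beta$, (5.5) thus bounds $\int\psi p_n\zeta(\rho_n)$. Letting $k\to\infty$ proves the first assertion with $q_0=1+\beta/\gamma$.

Now (5.5) holds for all $G\in\mathcal X^{3\times3}$. By Lemma 5.1 and interpolation, $\phi_n\to\phi:=\Delta^{-1}\operatorname{div}\overline G$ in every $L^q(U_T)$, $q<\infty$. Also $\nabla\phi_n\to\nabla\phi$ in $L^2(0,T;H^{-1})$, so that
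$$\dot\phi_n\rightharpoonup\partial_t\phi+(u\cdot\nabla)\phi\quad\text{in }L^s(0,T;W^{1,s}).$$
By (5.3), the right-hand side of (5.5) converges to the same expression formed with the limit functions. The weak limit of (5.1), tested by $\psi\phi$, identifies this expression as $\int\psi\,\overline\Pi:\nabla\phi$. Hence $\overline{\Pi:\mathcal QG}=\overline\Pi:\mathcal Q\overline G$ in $\mathcal O$, which is (5.4). $\square$

### 5.3 Oscillations of the velocity gradient

For $h\in\mathcal Z$ we introduce the covariance
$$\Gamma[h]:=\overline{h(\rho_n)\operatorname{div}u_n}-\langle h\rangle\operatorname{div}u.$$
By (H3), both $\Gamma[h]$ and $\operatorname{div}u$ vanish almost everywhere outside of $\mathcal O$. The next result replaces the effective viscous flux identity.

**Proposition 5.1.** *We have $\operatorname{Var}r^\gamma\in L^1(\mathcal O)$. Further, there is a function $\Gamma\in L^1(U_T)$ with*
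$$\Gamma\ge-c\,|\nabla u|^2\operatorname{Var}\mathbb C\quad\text{a.e. in }U_T\tag{5.6}$$
*and with the following property. If $h_k\in\mathcal Z$ satisfy $|h_k'(r)|\le cr^{\gamma-1}$ uniformly in $k$, and $h_k(r)\to\lambda_0r^\gamma$ pointwise for some $\lambda_0\in\mathbb R$, then $\Gamma[h_k]\to\lambda_0\Gamma$ in $L^1(U_T)$.*

**Proof.** *Step 1: The projected gradient.* Define elements of $\mathcal H^{3\times3}$ by
$$\xi:=\mathsf P(\nabla u_n)-\nabla u,\qquad\Sigma:=\mathsf P(\mathbb S_n).$$
Write $\mathsf C$ for the multiplication by $\mathbb C_n(t,x,\rho_n)$. Lemma 5.2 gives
$$\overline\xi=\overline{\mathsf R\xi}=0,\qquad\mathcal Q\xi=\xi,\qquad\Sigma=\mathbb L(\nabla u+\xi)-\mathsf R\,\mathsf C(\nabla u+\xi).$$
The product of a constant sequence with $\xi$ or $\mathsf R\xi$ has weak limit zero. Using (3.2) and Lemma 5.2 (ii), we obtain
$$\begin{aligned}\overline{\Sigma:\xi}&=\overline{|\xi|_{\mathbb L}^2}-\overline{\mathsf C\xi:\mathsf R\xi}-\overline{(\mathsf C-\langle\mathbb C\rangle)\nabla u:\mathsf R\xi}\\&\ge(1-c_0)\,\overline{|\xi|_{\mathbb L}^2}-c|\nabla u|(\operatorname{Var}\mathbb C)^{1/2}\Big(\overline{|\xi|_{\mathbb L}^2}\Big)^{1/2}\\&\ge-c|\nabla u|^2\operatorname{Var}\mathbb C.\end{aligned}\tag{5.7}$$

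*Step 2: The variance of the pressure.* Set $p^k_n:=T_k(\rho_n)^\gamma$ and choose $G=p^k\operatorname{Id}$ in (5.4). The function $\operatorname{tr}\mathcal QG_n$ differs from $p_n^k$ by the spatial mean of $p_n^k$. This mean converges strongly by Lemma 5.1, so it does not contribute.

Both $T_k^\gamma$ and $r^\gamma-T_k^\gamma$ are non-decreasing, so their covariance is non-negative. Hence, almost everywhere in $\mathcal O$,
$$\operatorname{Var}T_k^\gamma\le\langle r^\gamma T_k^\gamma\rangle-\langle r^\gamma\rangle\langle T_k^\gamma\rangle=\overline{\Sigma:\mathcal Q(G-\overline G)}\le\Big(\overline{|\Sigma|^2}\Big)^{1/2}\big(3\operatorname{Var}T_k^\gamma\big)^{1/2}.$$
Fatou's lemma yields $\operatorname{Var}r^\gamma\le3\overline{|\Sigma|^2}$ in $\mathcal O$, and the right-hand side is integrable.

*Step 3: The oscillating part of the pressure.* We have
$$\big\|\mathbf 1_{\mathcal O}(p^k-\overline{p^k})-\mathbf 1_{\mathcal O}(p^l-\overline{p^l})\big\|^2=\int_{\mathcal O}\operatorname{Var}(T_k^\gamma-T_l^\gamma).$$
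By Step 2, $|r^\gamma-(r')^\gamma|^2$ is integrable with respect to $d\omega\,d\omega\,dx\,dt$ over $\mathcal O$. By dominated convergence, the right-hand side therefore tends to zero as $k,l\to\infty$. Thus $\mathbf 1_{\mathcal O}(p^k-\overline{p^k})$ converges to some $\pi\in\mathcal H$.

The same argument, applied to $h_k-\lambda_0T_k^\gamma$, gives $\mathbf 1_{\mathcal O}(h_k(\rho_n)-\langle h_k\rangle)\to\lambda_0\pi$ in $\mathcal H$. Consequently
$$\Gamma[h_k]=\overline{\mathbf 1_{\mathcal O}\big(h_k(\rho_n)-\langle h_k\rangle\big)\operatorname{tr}\xi}\to\lambda_0\Gamma\ \text{ in }L^1(U_T),\qquad\text{where }\ \Gamma:=\overline{\pi\operatorname{tr}\xi}.$$

*Step 4: Testing by $\xi$.* By Lemma 5.3, $p_n^k-p_n\to0$ in $L^q_{\rm loc}(\mathcal O)$ for $q<q_0$ as $k\to\infty$, uniformly for large $n$. We can therefore rewrite (5.4) as
$$\overline{\pi\operatorname{tr}\mathcal QG}=\overline{\Sigma:\mathcal Q(G-\overline G)}\quad\text{a.e. in }\mathcal O.$$
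Both sides are continuous as maps of $G$ from $\mathcal H^{3\times3}$ into $L^1(\mathcal O)$. The identity thus extends to $G=\xi$, and gives $\Gamma=\overline{\Sigma:\xi}$ in $\mathcal O$. Outside of $\mathcal O$ we have $\Gamma=0$. Now (5.6) follows from (5.7). $\square$

### 5.4 Continuity equation

Set $z:=\langle r^\gamma\rangle$ and define the relative defect
$$\theta:=1-\rho^\gamma/z\in[0,1)\ \text{ on }\{\rho>0\},\qquad\theta:=0\ \text{ on }\{\rho=0\}.$$
By strict convexity, $\omega_{t,x}$ is a Dirac mass wherever $\theta=0$. We claim that
$$\operatorname{Var}\mathbb C\le c\,\theta,\qquad z\theta\le\gamma(\operatorname{Var}r^\gamma)^{1/2}.\tag{5.8}$$
Only the case $\rho>0$ needs a proof. The function $\mathbb C$ is bounded and Lipschitz in $\ln r$. With $y:=r/\rho$ this gives
$$|\mathbb C(r)-\mathbb C(\rho)|^2\le c\min\big(1,|y-1|^2\big)\le c\min\big(1,\,y^\gamma-1-\gamma(y-1)\big).$$
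Averaging, we find $\operatorname{Var}\mathbb C\le c\min(1,\theta/(1-\theta))\le2c\theta$. For the second estimate, the inequality $y^{1/\gamma}\ge1-|y-1|$ with $y=r^\gamma/z$ gives
$$\rho z^{-1/\gamma}\ge1-z^{-1}(\operatorname{Var}r^\gamma)^{1/2},$$
and Bernoulli's inequality concludes the proof of (5.8).

By Lemma 5.1 we can pass to the limit in (2.2). For $\zeta=T_k$ and $\zeta=T_k^\gamma$ we obtain
$$\mathcal L\langle\zeta\rangle=\langle\zeta-r\zeta'\rangle\operatorname{div}u-\Gamma[r\zeta'-\zeta],\qquad\langle\zeta\rangle=\zeta(\rho_0)\ \text{ for }t<0.\tag{5.9}$$
Proposition 5.1 applies to both families $r\zeta'-\zeta$. As $k\to\infty$, it gives
$$\Gamma_k^1:=\Gamma[rT_k'-T_k]\to0,\qquad\Gamma_k^2:=\Gamma[r(T_k^\gamma)'-T_k^\gamma]\to(\gamma-1)\Gamma\quad\text{in }L^1(U_T).$$

Fix $0<\ell<1<N$ and $\varepsilon>0$, and set
$$W:=T_N-T_\ell\geq 0,\qquad\Lambda(\theta):=\frac\theta{\theta+\varepsilon},\qquad\Phi(y,z):=W(y)\,\Lambda\Big(1-\frac{y^\gamma}z\Big).$$
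As $W$ vanishes on $[0,\ell]$, the function $\Phi$ is of class $C^1$ on the convex set $\{y\ge0,\ z\ge y^\gamma\}$. On this set $\Phi$, $\nabla\Phi$, $y\Phi_y$ and $z\Phi_z$ are bounded, and
$$\Phi-y\Phi_y-\gamma z\Phi_z=(W-yW')\Lambda,\qquad0\le\Phi_z=W\Lambda'\,\frac{y^\gamma}{z^2}\le\ell^{1-\gamma}\Lambda'.\tag{5.10}$$

By Jensen's inequality, the pair $(\langle T_k\rangle,\langle T_k^\gamma\rangle)$ takes its values in this set. We evaluate $\Phi$ at this pair. The result vanishes for $t<0$. By (5.9) and Lemma 8.2 (ii) it satisfies
$$\mathcal L\Phi=\Big(\Phi-\langle rT_k'\rangle\Phi_y-\langle r(T_k^\gamma)'\rangle\Phi_z\Big)\operatorname{div}u-\Phi_y\Gamma_k^1-\Phi_z\Gamma_k^2.$$
Since $0\le rT_k'\le T_k$, the bracket is bounded uniformly in $k$. We integrate over $(0,t)\times U$ and let $k\to\infty$. By dominated convergence and (5.10), for almost all $t$,
$$\int_UW(\rho)\Lambda(\theta)(t)\,dx=\int_0^t\!\!\int_U\big(W(\rho)-\rho W'(\rho)\big)\Lambda(\theta)\operatorname{div}u-(\gamma-1)\Phi_z(\rho,z)\,\Gamma.$$

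We have $|W(\rho)-\rho W'(\rho)|\le\rho\mathbf 1_{\{\rho>N\}}+2\ell$ and $\Lambda(\theta)\le\min(1,\theta/\varepsilon)$. Together with (5.6), (5.8) and (5.10), this yields
$$\int_UW(\rho)\Lambda(\theta)(t)\,dx\le\frac1\varepsilon\int_{\mathcal O\cap\{\rho>N\}}\rho\theta\,|\operatorname{div}u|+2\ell\int_{U_T}|\operatorname{div}u|+c\,\ell^{1-\gamma}\int_{U_T}|\nabla u|^2\frac{\varepsilon\theta}{(\theta+\varepsilon)^2}.$$

On $\{\rho>1\}$ we have $\rho\theta\le z\theta$, and $z\theta\in L^2(\mathcal O)$ by (5.8) and Proposition 5.1. The first term on the right therefore vanishes as $N\to\infty$. The last term then vanishes as $\varepsilon\to0$, by dominated convergence. We are left with
$$\int_U\big(\rho-T_\ell(\rho)\big)\mathbf 1_{\{\theta>0\}}(t)\,dx\le2\ell\,\|\operatorname{div}u\|_{L^1(U_T)}.$$
Letting $\ell\to0$, we conclude that $\theta=0$ almost everywhere. Hence $\rho_n\to\rho$ in measure. Together with (H1), (5.3) and Lemma 5.3, this proves Theorem 5.1. $\square$

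**Remark 5.1.** Theorem 5.1 fails if $\mathbb C$ is only Hölder continuous in $r$. Let $U$ have period $2\pi$, let $\mathcal O=U_T$ and fix $\beta\in[\frac12,1)$. Let $\varphi$ be a $2\pi$-periodic Lipschitz function with $\varphi'=\pm1$, and let $\dot s_n=s_n^\beta$, $s_n(0)=1/n$. At the point $x_1=y+s_n(t)\varphi(ny)/n$ we set
$$\rho_n:=\big(1+s_n\varphi'(ny)\big)^{-1},\qquad u_n:=\big(\dot s_n\varphi(ny)/n,\ \sin x_1,\ \cos x_1\big).$$
Define $h(r):=r^\gamma-1-r\operatorname{sgn}(1-r)|1/r-1|^\beta$ near $r=1$, and continue it by constants so that $|h|\le\frac12$. Consider the stress
$$\mathbb S=\nabla u+h(\rho)\big(\cos x_1\,\partial_1u_2-\sin x_1\,\partial_1u_3\big)e_1\otimes e_1.$$
For small $T$ and large $n$, the first column of $\mathbb S_n-\rho_n^\gamma\operatorname{Id}$ equals $(-1,\cos x_1,-\sin x_1)$. So (5.1) holds with $f_n$ bounded in $L^\infty$. The initial densities converge uniformly to $1$. Nevertheless $s_n(t)\ge((1-\beta)t)^{1/(1-\beta)}$, so the oscillations of $\rho_n$ persist for $t>0$.

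## 6 Limit passage in the time discretization

We fix $\eta$ and consider the solutions from Proposition 4.1. For a subsequence,
$$\rho_n\overset*\rightharpoonup\rho\ \text{ in }L^\infty(0,T;L^\gamma),\qquad u_n\rightharpoonup u\ \text{ in }L^2(0,T;H^1_0),\qquad B_n\rightharpoonup B\ \text{ in }L^2(0,T;V),$$
and (3.1) holds. The operators $K_n$ and $K_n^*$ converge strongly to the identity on $L^q((0,t)\times U)$ for all $t$ and $1<q<\infty$.

### 6.1 Induction equation

By interpolation, $B_n$ is bounded in $L^4(0,T;L^3)$ and in $L^{10/3}(Q)$. For fixed $b\in\bigcup_nV_n$, the right-hand side of (3.5) is therefore bounded in $L^{4/3}(0,T)$. Since $V$ is compactly embedded in $L^2$, we obtain $B_n\to B$ in $L^2(Q)$ and, for a further subsequence, almost everywhere. Hence
$$R_{1/n}u_n\times[B_n]_n\rightharpoonup u\times B,\qquad K_nf_{B_n}\rightharpoonup\operatorname{curl}B\times B\quad\text{in }L^{5/4}(Q).$$
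We can now pass to the limit in (3.5) and obtain the induction equation for test functions with values in $V$. By the Helmholtz decomposition it holds for all $b\in\mathcal D([0,T)\times\Omega)$, because gradients are curl-free and orthogonal to $B$ and $B_0$.

### 6.2 Continuity and momentum equation

We apply Theorem 5.1 with $\mathcal O=Q$, $f_n=\rho_ng+K_nf_{B_n}$ and
$$\mathbb C_n(t,x,r)Z=\mathbf 1_\Omega\big(\mathbb LZ-\tilde{\mathbb A}(t,x,r,B_n)Z-\eta^{-1}\chi[u_n]Z^{\rm sym}\big).$$
Hypothesis (H4) follows from (1.3), (3.1), (3.2) and the pointwise convergence of $B_n$. The theorem gives $\rho_n\to\rho$ in $L^1(Q)$, so (2.2) holds in the limit.

Moreover, the bounded sequence $\mathbb C_n(t,x,\rho_n)$ converges in measure. Thus $\mathbb S_n\rightharpoonup\mathbb A_\eta\nabla u$ in $L^2(Q)$. The pressure and the convective term converge by Theorem 5.1. Test functions need not vanish at $t=0$, since the $L^\infty(0,T;L^1)$-bound shows that the pressure contributes only $O(\tau)$ on $(0,\tau)$. We can therefore pass to the limit in (3.4).

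### 6.3 Energy inequality

We use an elementary fact. Let $\mathcal A_n$ and $\mathcal A$ be bounded operators on a Hilbert space, with $(\mathcal A_nw,w)\ge0$ for all $w$. Expanding $(\mathcal A_n(v_n-v),v_n-v)\ge0$ shows that
$$v_n\rightharpoonup v,\quad\mathcal A_nv\to\mathcal Av,\quad\mathcal A_n^*v\to\mathcal A^*v\quad\Longrightarrow\quad\liminf_n(\mathcal A_nv_n,v_n)\ge(\mathcal Av,v).\tag{6.1}$$
By (3.2), this applies to $\mathcal A_n=\mathbb L-K_n\mathbb C_n(t,x,\rho_n)$ and $v_n=\nabla u_n$ in $L^2((0,t)\times U)$. It also applies to the magnetic dissipation. The energy is weakly lower semicontinuous after integration against a non-negative function of time. We can thus pass to the limit in (4.1). Recalling (1.5), we have proved the following.

**Proposition 6.1.** *For every $\eta>0$ there are functions $(\rho_\eta,u_\eta,B_\eta)$ which satisfy (2.2). They also satisfy (2.3) and (2.4) for all $\phi,b\in\mathcal D([0,T)\times\Omega)$, with $\alpha=\alpha[u_\eta]$ and with the replacements*
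$$\mathbb A\mathbb D(u)\ \rightsquigarrow\ \big(\mathbb A+\eta^{-1}\chi[u_\eta]\big)\mathbb D(u),\qquad\alpha\operatorname{curl}B\ \rightsquigarrow\ \big(\alpha+\eta^{-1}\chi^0[u_\eta]\big)\operatorname{curl}B.$$
*The inequality (2.5) holds with the additional term*
$$\frac1\eta\int_0^t\!\!\int_\Omega\chi[u_\eta]\,|\mathbb D(u_\eta)|^2+\chi^0[u_\eta]\,|\operatorname{curl}B_\eta|^2\tag{6.2}$$
*on its left-hand side.*

## 7 Limit passage in the penalization method

By (1.4), (1.5) and Gronwall's lemma, the energy, the term (6.2) and the norms of $u_\eta$ and $B_\eta$ in $L^2(0,T;H^1)$ are bounded independently of $\eta$. We choose a sequence $\eta\to0$ along which $(\rho_\eta,u_\eta,B_\eta)$ converges weakly to some $(\rho,u,B)$. We define
$$S^i(t):=\{x\in\mathbb R^3:\ d^i[u](t,x)<\delta\},$$
and form $Q^s$, $Q^0$ and $Q^f$ from these sets. Their boundaries have measure zero.

By (3.1) and the bound on (6.2),
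$$\mathbb D(u_\eta)\to0\ \text{ in }L^2_{\rm loc}(Q^s),\qquad\operatorname{curl}B_\eta\to0\ \text{ in }L^2_{\rm loc}(Q^0).\tag{7.1}$$
Also by (3.1), $\chi[u_\eta]$ vanishes for small $\eta$ on every compact subset of $[0,T)\times\Omega$ disjoint from $\overline{Q^s}$. The same holds for $\chi^0[u_\eta]$ and $\overline{Q^0}$.

### 7.1 Compatibility of the velocity field

We follow [12]. The set $S^i(t)$ is open and connected. By (7.1), $u(t)$ coincides there with a rigid velocity field $u^i(t)$ for almost all $t$. A radial mollifier reproduces affine functions, so $R_\delta u=u^i$ on $X[u](t;N^i)$. In particular, the coefficients of $u^i$ are square integrable in time.

It follows that on $N^i$ the flow $X[u]$ agrees with the flow $X^i$ of $u^i$, which consists of isometries. Taking $\delta$-neighbourhoods, we get $S^i(t)=X^i(t;S^i_0)$. Hence $u$ is compatible with the $X^i$. By Lemma 8.3, the bodies remain disjoint and inside $\Omega$. Thus $\alpha[u]$ is the resistivity of Section 1.3.

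### 7.2 Induction equation

In a cylinder compactly contained in $Q\setminus\overline{Q^0}$, the induction equation has no penalization term for small $\eta$. The Aubin-Lions lemma gives $B_\eta\to B$ in $L^2_{\rm loc}(Q\setminus\overline{Q^0})$, and we may assume pointwise convergence there. Together with (7.1), this implies $\operatorname{curl}B=0$ in $Q^0$ and
$$\operatorname{curl}B_\eta\times B_\eta\rightharpoonup\operatorname{curl}B\times B\ \text{ in }L^{5/4}(Q),\qquad u_\eta\times B_\eta\rightharpoonup u\times B\ \text{ in }L^{5/4}(Q\setminus Q^0).$$
For $b\in\mathcal Y(S)$ and small $\eta$ we have $\chi^0[u_\eta]\operatorname{curl}b=0$. We therefore obtain (2.4).

### 7.3 Continuity and momentum equation

We apply Theorem 5.1 with $\mathcal O=Q^f$, with $K$ the identity, and with
$$\mathbb C_\eta(t,x,r):=\mathbf 1_{Q^f}\big(\mathbb L-\tilde{\mathbb A}(t,x,r,B_\eta)\big).$$
Here $\nu_1$ is chosen as in Section 3 for the tensor $\tilde{\mathbb A}$, so it does not depend on $\eta$. Hypothesis (H4) follows from Section 7.2. Hypothesis (H3) follows from (1.5), from (7.1) and from the vanishing of $\chi[u_\eta]$ on compact subsets of $Q^f$.

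Hence $\rho_\eta\to\rho$ in $L^1(Q)$, and (2.2) holds. The viscous stress, the pressure and the convective term converge in $Q^f$ as in Section 6.2. For $\phi\in\mathcal T(S)$, the support of $\mathbb D(\phi)$ does not meet $\overline{Q^s}$. We can therefore pass to the limit and obtain (2.3).

### 7.4 Proof of the main result

The compatibility condition and the equations (2.2)–(2.4) were established in Sections 7.1–7.3. As a renormalized solution, $\rho$ belongs to $C([0,T];L^1)$, see [13, Proposition 4.3].

It remains to pass to the limit in the energy inequality. We drop the non-negative term (6.2) and apply (6.1) to $\tilde{\mathbb A}(t,x,\rho_\eta,B_\eta)$ and $\nabla u_\eta$. Its assumptions hold because $\mathbb A(t,x,\rho_\eta,B_\eta)$ converges in measure in $Q^f$, while $\mathbb D(u)=0$ in $Q^s$. The remaining terms are treated as in Section 6.3. This gives (2.5) and completes the proof of Theorem 2.1. $\square$

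## 8 Appendix

The first lemma is the existence theorem of Lions and Feireisl [15, 17], in the form given in [19, Theorem 7.7].

**Lemma 8.1.** *Let $\Omega$, $\gamma$, $\rho_0$ and $(\rho u)_0$ be as in Theorem 2.1. Let $\nu_1>0$ and $g,f\in L^\infty(Q)$. Then there exist*
$$0\le\rho\in L^\infty(0,T;L^\gamma)\cap C([0,T];L^1),\qquad u\in L^2(0,T;H^1_0),$$
*with $\rho u\in C_{\rm weak}([0,T];L^{2\gamma/(\gamma+1)})$, which attain the initial data and satisfy (2.2) and*
$$\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\rho^\gamma=\nu_1(\Delta u+\nabla\operatorname{div}u)+\rho g+f\quad\text{in }\mathcal D'(Q).$$
*For almost all $t$,*
$$\Big[\int_\Omega\frac{|\rho u|^2}{2\rho}+\frac{\rho^\gamma}{\gamma-1}\Big]_0^t+\nu_1\int_0^t\!\!\int_\Omega|\nabla u|^2+|\operatorname{div}u|^2\le\int_0^t\!\!\int_\Omega(\rho g+f)\cdot u.$$

The energy is convex and lower semicontinuous in $(\rho,\rho u)$. The inequality therefore extends to every $t$, and the values at any time are again admissible initial data.

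The second lemma contains the commutator estimates of Calderón and Coifman-Meyer [8, 9] and of DiPerna and Lions [10]. The periodic version of the former follows from the Euclidean one by a partition of unity. Part (ii) follows from part (i) by mollification.

**Lemma 8.2.**

*(i) Let $2<q<\infty$ and $1/s=1/2+1/q$. If $\mathcal K$ is $\mathcal Q_{ij}$ or $R_\varepsilon$, then*
$$\|\operatorname{div}(u\,\mathcal Kv)-\mathcal K\operatorname{div}(uv)\|_{L^s(U)}\le c\,\|u\|_{H^1(U)}\|v\|_{L^q(U)},$$
*with $c$ independent of $\varepsilon$. For $\mathcal K=R_\varepsilon$, the left-hand side tends to zero with $\varepsilon$.*

*(ii) Let $I$ be a bounded interval and $u\in L^2(I;H^1(U))$. Let $v$ take values in a closed convex subset of $\mathbb R^2$, with $v\in L^q(I\times U)$ for all $q<\infty$ and $\mathcal Lv\in L^s(I\times U)$ for some $s>1$. If $\Phi$ is of class $C^1$ on this set and $\nabla\Phi$ grows at most polynomially, then*
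$$\mathcal L\Phi(v)=\nabla\Phi(v)\cdot\mathcal Lv+\big(\Phi(v)-v\cdot\nabla\Phi(v)\big)\operatorname{div}u.$$

The last lemma is taken from [12, Proposition 5.1, Lemma 3.1 and Corollary 3.1].

**Lemma 8.3.** *If $u_n\rightharpoonup u$ in $L^2(0,T;H^1_0(\Omega))$, then $X[u_n]\to X[u]$ locally uniformly on $[0,T]\times\mathbb R^3$. If $u\in L^2(0,T;H^1_0(\Omega))$ is compatible with isometries $X^i$, and the sets $S^i_0$ are as in Theorem 2.1, then the sets $X^i(t;S^i_0)$ are disjoint subsets of $\Omega$ for all $t$.*
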